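\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\let\epsilon=\varepsilon
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\title{Growth of dynamical zeta functions for Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the meromorphic continuation of the Ruelle zeta function of any $C^\infty$ Anosov flow in terms of the $C^k$ norms of its generator. For $s$-Gevrey flows in dimension $n$ the resulting order, $1+(n-1)s$, is shown to be attained, while a generic time change of any Anosov flow has a zeta function of infinite order. The trace formula for resonances holds, with absolute convergence, when the $C^k$ norms are $\exp(o(k^2))$, and this threshold is sharp.
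\end{abstract}

\maketitle

\addtocounter{section}{1}

Let $\varphi_t=\exp tV$ be a $C^\infty$ Anosov flow on a compact connected manifold $X$ of dimension $n$. In this paper we estimate, from above and from below, the continuations of
\[
\zeta_{\rm R}(\lambda)=\prod_{\gamma^\sharp}(1-e^{i\lambda T_\gamma^\sharp}),\qquad
\zeta_1(\lambda)=\exp\bigg(-\sum_\gamma\frac{T_\gamma^\sharp e^{i\lambda T_\gamma}}{T_\gamma|\det(I-\cP_\gamma)|}\bigg),\qquad \Im\lambda\gg1 .
\]
Here $\gamma$ runs over closed orbits and $\gamma^\sharp$ over primitive ones, $T_\gamma$ and $T_\gamma^\sharp$ are the period and the primitive period, and $\cP_\gamma=d\varphi_{-T_\gamma}|_{E_s\oplus E_u}$. The zeros of $\zeta_1$ are the Pollicott--Ruelle resonances.

To measure the smoothness of $V$, fix a real analytic structure on $X$ and a finite atlas of analytic charts, each extending past the closure of its domain. Let $|V|_j$ be the supremum of the derivatives of order $j$ in these charts, and put
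\[
\rho_k(V):=\max\Big(1,\ \max_{2\le j\le k}\big(|V|_j/j!\big)^{1/(j-1)}\Big).
\]
Thus $V$ is $s$-Gevrey (analytic, if $s=1$) exactly when $\rho_k(V)=\cO(k^{s-1})$.

\begin{theo}\label{t:upper}
For every $C^\infty$ Anosov flow, $\zeta_1$ is entire and $\zeta_{\rm R}=D_+/D_-$, where $D_\pm$ are entire and tend to $1$ as $\Im\lambda\to+\infty$. There exists $C$ such that each of the functions $F=\zeta_1,D_+,D_-$ satisfies
\begin{equation}\label{e:main}
\log|F(\lambda)|\le Ck\big(|\lambda|+k\rho_k(V)\big)^{n-1}\qquad\text{for }k\ge C,\quad \Im\lambda\ge -k/C .
\end{equation}
\end{theo}

By Jensen's formula, $\zeta_{\rm R}$ and $\zeta_1$ then have $\cO(r^n\rho_{\lceil Cr\rceil}(V)^{n-1})$ zeros and poles in $|\lambda|<r$.

The continuation itself is due to Giulietti--Liverani--Pollicott \cite{GLP}, and a microlocal proof is the main result of Dyatlov--Zworski \cite{DZ}. See \cite{BS} for non-orientable bundles and \cite{DG} for Axiom A flows. These papers give no bound on growth in large discs. For analytic flows the order is at most $n$ by the work of Rugh \cite{Ru} and Fried \cite{Fr}. For $s$-Gevrey flows Guedes Bonthonneau--J\'ez\'equel \cite{GJ} bounded the order by $ns$. Recently J\'ez\'equel \cite{J5} proved, also for basic sets, that $\log|\zeta_1|\le C\langle\lambda\rangle^{1+(n-1)s}$, with an extra logarithm when the exponent is an integer. Theorem~\ref{t:upper} applies to all smooth Anosov flows, and in the Gevrey case it removes that logarithm.

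The next two theorems show that the growth allowed by \eqref{e:main} really occurs. For real $f\in C^\infty(X)$ with $\sup|f|<\frac12$, the time change $V_f:=V/(1+f)$ is again Anosov. Choose either $\zeta_{\rm R}$ or $\zeta_1$, and let $N_f(r)$ be the number of zeros in $|\lambda|<r$ of that function for $V_f$. A property is \emph{generic} if it holds on a residual subset of $\{\sup|f|<\frac12\}$.

\begin{theo}\label{t:lower}
Let $V$ generate a $C^\infty$ Anosov flow.

1. Let $\Psi:(0,\infty)\to(0,\infty)$ be arbitrary. For generic $f\in C^\infty(X;\RR)$ we have $N_f(r)>\Psi(r)$ for an unbounded set of $r$. In particular, $\zeta_{\rm R}$ and $\zeta_1$ generically have infinite order.

2. Suppose that $\rho_k(V)=\cO(\omega_k)$, where $\omega_k$ is nondecreasing and $\omega_k\ge k^\alpha$ for some $\alpha>0$. Then there exist $A,c,\delta>0$ such that, for generic $f$ in the real Banach space with norm
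\begin{equation}\label{e:Eom}
\sup|f|+\sup_{k\ge1}\frac{|f|_k}{k!\,(A\omega_k)^{k-1}},
\end{equation}
we have $\rho_k(V_f)=\cO(\omega_k)$, and $N_f(r)>r\,\omega_{\lfloor cr\rfloor}^{\delta}$ for an unbounded set of $r$.
\end{theo}

\begin{theo}\label{t:gevrey}
For every $n\ge3$ and $s\ge1$ there is an $s$-Gevrey Anosov flow in dimension $n$, with orientable stable and unstable bundles, for which $\zeta_{\rm R}$ and $\zeta_1$ both have order exactly $1+(n-1)s$. This number is also the exponent of convergence of its resonances.
\end{theo}

Hence the exponents of Rugh, Fried and J\'ez\'equel cannot be lowered in any dimension, not even after the cancellations between $D_+$ and $D_-$.

The question of finite order was raised in \cite{DZ} because of the conjectural trace formula
\begin{equation}\label{e:trace}
\sum_{\zeta_1(\mu)=0}\hat\phi(\mu)=\sum_\gamma\frac{T_\gamma^\sharp\,\phi(T_\gamma)}{|\det(I-\cP_\gamma)|},\qquad \phi\in C_{\rm c}^\infty((0,\infty)),
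\end{equation}
where $\hat\phi(\mu)=\int\phi(t)e^{-i\mu t}dt$. J\'ez\'equel \cite{J2} proved it, with absolute convergence, when $\|V\|_{C^k}\le C\exp(Ck^\upsilon)$ for some $\upsilon<2$. Examples for weighted open hyperbolic systems (\cite{J1}, see also \cite{JT}) suggested that smoothness alone gives neither \eqref{e:trace} nor a bound on the number of resonances. As far as we know, no Anosov flow was known to behave in this way.

\begin{theo}\label{t:trace}
1. If $\|V\|_{C^k}\le\exp(o(k^2))$, then \eqref{e:trace} holds and its left hand side converges absolutely.

2. For every $\epsilon>0$ there is an Anosov flow with $\|V\|_{C^k}\le C\exp(\epsilon k^2)$ such that $\sum|\hat\phi(\mu)|=\infty$ for some $\phi\in C_{\rm c}^\infty((0,\infty))$.

3. For a generic $C^\infty$ time change of any Anosov flow, every open interval in $(0,\infty)$ supports a test function with $\sum|\hat\phi(\mu)|=\infty$.
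\end{theo}

We now describe the proofs. For Theorem~\ref{t:upper} we pass to hyperbolic maps between transversal discs, as in \cite{Ru,Fr,JZ,J5}. Those papers use Markov partitions and must correct for orbits counted more than once. We use smooth cutoffs, arranged so that each orbit is counted exactly once; compare the monodromy operators of \cite{NSZ} in scattering theory. The resulting operator is written in a weighted Fourier basis, as in \cite{FR}, and split into a triangular part and a trace class part. That splitting is due to Baladi--Tsujii \cite{BT}, and it was made quantitative for expanding maps of the circle in \cite{J3}.

For the lower bounds, suppose that the number of zeros is controlled for all time changes in a small ball. By convexity of averaged counting functions, the control passes to complex time changes, then to small potentials, and finally to large weights. We choose a weight which isolates many closed orbits, and these produce too many zeros. Plurisubharmonic functions were brought into resonance counting by Christiansen \cite{Ch}, and were applied to analytic maps in \cite{BN,J4}. There they spread the growth of a known example to other systems. Here no example is available at the outset, and we also use convexity in the spectral variable.

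\medskip\noindent\textbf{Remarks}. (i) Parts 2 and 3 of Theorem~\ref{t:trace} say that the sum in \eqref{e:trace} has no value independent of the order of its terms. We do not rule out convergence under a particular summation method.

\noindent(ii) The exponent $\delta$ in Theorem~\ref{t:lower} is not claimed to be optimal. Time changes do not preserve the class of contact flows, so our lower bounds say nothing about geodesic flows.

\smallsection{Organization of the paper}
Standard material is collected in \S\ref{s:prelim}, with proofs in Appendix~\ref{s:app}. Theorem~\ref{t:upper} is proved in \S\ref{s:upper}, Theorems~\ref{t:lower} and~\ref{t:gevrey} in \S\ref{s:lower}, and Theorem~\ref{t:trace} in \S\ref{s:trace}.

\smallsection{Notation}
We put $d=n-1$ and $z=-i\lambda$. Zeros are counted with multiplicity. The positive constants $c,C$ may change from line to line, and they do not depend on $k$ unless this is indicated.

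\section{Preliminaries}\label{s:prelim}

\subsection{Closed orbits}
To treat $\zeta_{\rm R}$ and $\zeta_1$ together, let $c_\gamma=T_\gamma^\sharp/T_\gamma$ in the first case and $c_\gamma=T_\gamma^\sharp/(T_\gamma|\det(I-\cP_\gamma)|)$ in the second. For $a\in C^\infty(X;\CC)$ put
\[
Z(z,a):=\exp\Big(-\sum_\gamma c_\gamma\, e^{-zT_\gamma-\int_\gamma a}\Big).
\]
Passing to $V_f$ replaces $T_\gamma$ by $T_\gamma+\int_\gamma f$ and preserves the conjugacy class of $\cP_\gamma$. The zeta function of $V_f$ is therefore $Z(z,zf)$.

For some $\theta>0$, each eigenvalue of $\cP_\gamma$ has modulus at least $e^{\theta T_\gamma}$ or at most $e^{-\theta T_\gamma}$. Let $J_\gamma=1$ in the first case, and let $J_\gamma$ be the modulus of the product of the expanding eigenvalues in the second. Then
\begin{equation}\label{e:cg}
c_\gamma=(T_\gamma^\sharp/T_\gamma)\,J_\gamma^{-1}\big(1+\cO(e^{-\theta T_\gamma})\big).
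\end{equation}
There are at most $Ce^{CT}$ closed orbits of period at most $T$ \cite[Lemma 2.2]{DZ}, so we can fix $\sigma_0>0$ with
\begin{equation}\label{e:sigma}
\sum_\gamma(1+T_\gamma)c_\gamma e^{-\sigma_0T_\gamma}\le\tfrac1{10}.
\end{equation}
For some $h_0>0$ and all large $T$, at least $e^{h_0T}$ primitive orbits have period at most $T$ \cite{Bo}. We also need the fact that closed orbits are separated. For each $t_1>0$ there are $\delta_0,L>0$ such that
\begin{equation}\label{e:sep}
\begin{gathered}
\varphi_t(x)=x,\quad\varphi_{t'}(x')=x',\quad t,t'\ge1,\quad|t-t'|\le\delta_0,\quad \operatorname{dist}(x,x')\le\delta_0e^{-Lt}\\
\Longrightarrow\quad x'=\varphi_\tau(x)\ \text{ for some }|\tau|\le t_1 .
\end{gathered}
\end{equation}
This is \cite[Lemma A.2]{DZ} for the vector field $t_1V$, in the limit $\epsilon\to0$.

\begin{lemm}\label{l:section}
There are finitely many disjoint closed discs transversal to $V$, each the image under some $\varphi_t$ of a disc in a coordinate hyperplane, with the following property. The interior of their union $\Sigma$ contains a compact set $\Sigma'$ which meets every orbit segment of some fixed length $t_{\max}$.
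\end{lemm}

\subsection{Holomorphic jets}
Let $k,\rho\ge1$. A \emph{model} of a smooth map at a point $x$ is a holomorphic map, defined on a complex ball centred at $x$, with the same derivatives of order at most $k$ at $x$. We call a map \emph{$(k,\rho)$-regular} if at each point it has a model on a ball of radius $c/\rho$ with differential bounded by $C$. Here $c,C$ must be independent of $k$, $\rho$ and the point. By Cauchy's inequalities, a regular map $F$ satisfies $\rho_k(F)\le C\rho$.

\begin{lemm}\label{l:jets}
Compositions of $(k,\rho)$-regular maps are $(k,\rho)$-regular, and so are their local inverses if the differential is uniformly invertible. If $\rho\ge\rho_k(V),\rho_k(a)$, then $V$ and $a$ are $(k,\rho)$-regular, and for bounded $t$ so are
\[
(t,x)\mapsto\varphi_t(x),\qquad(t,x)\mapsto\int_0^ta(\varphi_\tau(x))\,d\tau .
\]
The constants depend on $a$ only through a bound on $\|a\|_{C^1}$.
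\end{lemm}

In particular, flow box coordinates over transversal pieces of coordinate hyperplanes are regular. So are the times of flight and the Poincar\'e maps between the discs of Lemma~\ref{l:section}, for bounded times.

\subsection{Zeros in meromorphic families}
For a meromorphic function $F(v)$, finite and nonzero at $0$, put
\[
I(F,r):=\sum_{F(v)=0}\log^+(r/|v|).
\]

\begin{lemm}\label{l:convex}
Let $\Omega\subset\CC^2_{w,v}$ be either a product $\{p_1<|w|<p_2\}\times\{|v|<r_1\}$ or a logarithmically convex complete Reinhardt domain. Let $F$ be meromorphic in $\Omega$, and holomorphic and nonzero near $\Omega\cap\{v=0\}$. Then there is a function $N(w,r)\ge0$, defined for $(w,r)\in\Omega$, $r>0$, such that:

1. $I(F(w,\cdot),r)\le N(w,r)$, with equality for all but countably many $w$.

2. $N$ is subharmonic in $w$ and nondecreasing in $r$.

3. The mean $\overline N(p,r)$ of $N(w,r)$ over $|w|=p$ is convex in $(\log p,\log r)$.

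4. If $\Omega=\{|w|<3,\ |v|<r_1\}$ and $r<r_1\le1$, then $I(v\mapsto F(v,v),r)\le3\overline N(2r,r)$.
\end{lemm}

We also use Levi's extension theorem in the form given in \cite{KS}: a meromorphic function on a domain in $\CC^2$ extends meromorphically to the envelope of holomorphy. For a complete Reinhardt domain this envelope is the logarithmically convex hull.

\section{Upper bounds on determinants}\label{s:upper}

Let $o_\gamma=\pm1$ be the sign of the determinant of $\cP_\gamma$ on its expanding subspace, and let $d_+$ be the dimension of that subspace. Consider
\[
D(z,a):=\exp\bigg(-\sum_\gamma\frac{T_\gamma^\sharp}{T_\gamma}\frac{\kappa_\gamma\,e^{-zT_\gamma-\int_\gamma a}}{|\det(I-\cP_\gamma)|}\bigg),
\]
where either $\kappa_\gamma=1$, or $\kappa_\gamma=o_\gamma\tr\wedge^\nu\cP_\gamma$ for a fixed $0\le\nu\le d$.

\begin{prop}\label{p:upper}
The function $D(\cdot,a)$ is entire, and with $\rho=\max(\rho_{k+1}(V),\rho_{k+1}(a))$,
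\[
\log|D(z,a)|\le Ck(|z|+k\rho)^d\qquad\text{for }k\ge C,\quad\Re z\ge-k/C .
\]
The constant depends on $a$ only through a bound on $\|a\|_{C^1}$.
\end{prop}

The sign of $\det(I-\cP_\gamma)=\sum_\nu(-1)^\nu\tr\wedge^\nu\cP_\gamma$ is $(-1)^{d_+}o_\gamma$. Hence $\zeta_{\rm R}$ is the product of the determinants of the second kind, raised to the powers $(-1)^{\nu+d_+}$, and Theorem~\ref{t:upper} is the case $a=0$.

The bound is uniform for $a$ in bounded subsets of $C^\infty$. The Taylor series of $D$ at a point with $\Re z\gg1$ therefore converges locally uniformly in $z$, uniformly for such $a$. It follows that $D$ is continuous in $a\in C^\infty$, and that $Z(z,a)$ is jointly meromorphic when $a$ depends holomorphically on parameters.

In the rest of this section we replace $V$ by $-V$, so that $\cP_\gamma$ is the differential of the forward return map.

\subsection{A transfer operator on the cross-section}
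Take $\Sigma,\Sigma'$ from Lemma~\ref{l:section}, and let $t_{\min}>0$ be a lower bound for the time between intersections with $\Sigma$. Choose continuous Euclidean norms on $E_u$ and $E_s$ which $d\varphi_t$ expands, respectively contracts, by at least $e^{\theta t}$ for all $t\ge0$, decreasing $\theta$ if necessary. Identify $T\Sigma$ with $E_u\oplus E_s$ by projecting along $V$, and put $\beta=(1-e^{-\theta t_{\min}})/8$.

Cover $\Sigma'$ by finitely many small balls $O_i$ in the interior of $\Sigma$. On the disc containing $O_i$ take affine coordinates centred in $O_i$, in which $E_u\oplus E_s=\RR^{d_+}\oplus\RR^{d-d_+}$ at the origin, isometrically on each summand. If the balls are small, then $O_i\subset(-1,1)^d$, and each orbit segment from $O_i$ to $O_j$ of length in $(0,t_{\max}]$ continues to a smooth \emph{branch} $e:i\to j$,
\[
F_e(x)=\varphi_{\tau_e(x)}(x)\in\Sigma,\qquad x\in O_i,\qquad t_{\min}\le\tau_e\le t_{\max}+1 .
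\]
There are finitely many branches. By uniform continuity, for small enough balls there are constant matrices $A_e=\operatorname{diag}(A_e^u,A_e^s)$ with
\begin{equation}\label{e:cone}
\|dF_e(x)-A_e\|\le\frac\beta{8d},\qquad\|(A_e^u)^{-1}\|,\ \|A_e^s\|\le1-8\beta,\qquad\|A_e\|\le C_0 .
\end{equation}

These choices are independent of $k$. Next, by \cite[\S1.4]{H1}, there are $\chi_i,\tilde\chi_i\in C_{\rm c}^\infty(O_i;[0,1])$ whose derivatives of order $l\le k$ are bounded by $(Ck)^l$, such that $\tilde\chi_i=1$ on $\supp\chi_i$, and $\chi:=\sum\chi_i$ satisfies $\chi\le1$ and $\chi|_{\Sigma'}=1$. Let $U_e=1$ or $U_e=(\operatorname{sgn}\det A_e^u)\wedge^\nu dF_e^{T}$, according to the choice of $\kappa_\gamma$. For $e:i\to j$ define
\[
G_e(x)=\chi_i(x)\,\tilde\chi_j(F_e(x))\,e^{-z\tau_e(x)-\int_0^{\tau_e(x)}a(\varphi_tx)dt}\,U_e(x)\prod_{\substack{0<t<\tau_e(x)\\ \varphi_tx\in\Sigma}}\big(1-\chi(\varphi_tx)\big).
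\]
The last product is smooth because $\chi$ vanishes near $\partial\Sigma$, and it is zero for any segment longer than $t_{\max}$. We regard each $O_i$ as a subset of $\RR^d/2\pi\ZZ^d$ and let
\[
(\cL u)_i=\sum_{e:i\to j}G_e\cdot(u_j\circ F_e)
\]
act on the direct sum of the vector valued $L^2$ spaces of these tori. Its flat traces are
\[
\tr^\flat\cL^l:=\sum_{e_1,\dots,e_l}\ \sum_{F(x)=x}\frac{\tr\big(G_{e_1}(x)G_{e_2}(F_{e_1}x)\cdots G_{e_l}(F_{e_{l-1}}\cdots F_{e_1}x)\big)}{|\det(I-dF(x))|},
\]
where the branches form a closed chain and $F=F_{e_l}\circ\dots\circ F_{e_1}$.

\begin{lemm}\label{l:count}
For $\Re z\ge C$ the series $\sum_{l\ge1}u^l\tr^\flat\cL^l/l$ converges in $|u|<2$, and at $u=1$ it equals $-\log D(z,a)$.
\end{lemm}

\begin{proof}
Each term comes from a closed orbit $\gamma$. View $\gamma$ as the circle $\RR/T_\gamma\ZZ$, let $S$ be the set of times at which it meets $\Sigma$, and put $p=T_\gamma/T_\gamma^\sharp$. A term is specified by a nonempty set $S'\subset S$ of $l$ stops, a first stop in $S'$, and an index $i$ at each stop, modulo the free action of $\ZZ/p\ZZ$ by rotation. The choice of the first stop cancels the factor $1/l$. After summation over the indices, the cutoffs contribute
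\[
\frac1p\sum_{S'\ne\emptyset}\ \prod_{S'}\chi\prod_{S\setminus S'}(1-\chi)=\frac1p\Big(1-\prod_S(1-\chi)\Big)=\frac1p,
\]
because $\gamma$ meets $\Sigma'$. The remaining factors multiply to $\kappa_\gamma e^{-zT_\gamma-\int_\gamma a}/|\det(I-\cP_\gamma)|$. The series converges absolutely since the cutoff factors are nonnegative and $l\le T_\gamma/t_{\min}$.
\end{proof}

\subsection{Fourier coefficients}
Let $K\ge k\rho$, and let $z$ lie in
\[
\Omega_{k,K}=\{|z|<K,\ \Re z>-c_1k\},
\]
where $c_1\in(0,1]$ is chosen below. The contribution of $e$ to the matrix of $\cL$ is
\[
\cL_e(\xi,\eta)=(2\pi)^{-d}\int G_e(x)e^{i(\eta\cdot F_e(x)-\xi\cdot x)}dx,\qquad\xi,\eta\in\ZZ^d .
\]

\begin{lemm}\label{l:nonstat}
For each $\eta$, the sum over all $\xi$ with $|\xi-A_e^T\eta|\ge\beta(K+|\eta|)$ satisfies
\[
\sum_\xi\big(|\xi-A_e^T\eta|/K\big)^{2k}\,|\cL_e(\xi,\eta)|^2\le C^k .
\]
\end{lemm}

\begin{proof}
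Put $\delta=ck/K\le c/\rho$. The Taylor polynomials of order $k$ of the cutoffs are bounded by $C^k$ on complex balls of bounded radius, and $|z|\delta\le k$. By Lemma~\ref{l:jets}, applied with $k+1$, the function $G_e$ therefore has models bounded by $C^k$ on balls of radius $\delta$.

It suffices to sum over those $\xi$ for which a given component $t=(\xi-A_e^T\eta)_p$ is the largest in modulus. Then $|t|\ge|\xi-A_e^T\eta|/d\ge2r$, where $r=\beta(K+|\eta|)/2d$. Put $\psi=\partial_p\big(\eta\cdot(F_e(x)-A_ex)\big)$. By \eqref{e:cone}, $|\psi|\le r/4$. A model of $\psi$ varies by at most $C\rho\delta|\eta|$ on the ball of radius $\delta$, so it is bounded there by $r/2$ if $c$ is small.

Integrating by parts $k$ times in $x_p$ replaces $G_e$ by
\[
G^t=\big(i\partial_p\circ(\psi-t)^{-1}\big)^kG_e .
\]
This is holomorphic in complex $t$ for $|t|>r/2$, and it is $\cO(|t|^{-k})$ at infinity. Its value at $x$ can be computed from the models at $x$. We apply Cauchy's inequality $k$ times, decreasing the radius by $\delta/k$ each time. For $|t|=r$ this gives
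\[
|G^t|\le C^k(k/\delta)^k(2/r)^k\le(CK/r)^k .
\]
Hence $G^t=\sum_{l\ge k}(r/t)^lg_l$, where $|g_l|\le(CK/r)^k$ and $g_l$ does not depend on $\xi$. For $|t|\ge2r$ we get
\[
(|t|/K)^k|\cL_e(\xi,\eta)|\le\sum_{l\ge k}2^{k-l}(r/K)^k\,\big|(g_le^{i\eta\cdot F_e})^\wedge(\xi)\big| .
\]
Parseval's identity and the triangle inequality in $\ell^2$ finish the proof.
\end{proof}

We now define an escape function. Put $q(\xi)=|\xi_u|-|\xi_s|$. By \eqref{e:cone}, $q(A_e^T\eta)-q(\eta)\ge8\beta|\eta|$. If $|\eta|\ge K$ and $|\xi-A_e^T\eta|<\beta(K+|\eta|)$, then $q(\xi)-q(\eta)\ge4\beta|\eta|$ and $|\xi|\le(C_0+2)|\eta|$. So with $b=4\beta/(C_0+3)$ and
\[
m(\xi):=\big\lfloor b^{-1}\operatorname{arsinh}(q(\xi)/K)\big\rfloor,
\]
the mean value theorem gives
\begin{equation}\label{e:escape}
|\eta|\ge K,\quad|\xi-A_e^T\eta|<\beta(K+|\eta|)\quad\Longrightarrow\quad m(\xi)>m(\eta).
\end{equation}
The weight $W(\xi)=e^{-kbm(\xi)/4}$ satisfies $W(\xi)^{\pm1}\le C^k(1+|\xi|/K)^{k/4}$.

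\subsection{Proof of Proposition~\ref{p:upper}}
Write the matrix $M(\xi,\eta)=W(\xi)\cL(\xi,\eta)W(\eta)^{-1}$ as $M_0+M_1$, where $M_0$ consists of the entries with $m(\xi)>m(\eta)$. If $\Pi_j$ projects onto the frequencies with $m(\xi)=j$, then
\[
M_0=\sum_{l\ge1}e^{-kbl/4}\sum_{j\in\ZZ}\Pi_{j+l}\cL\Pi_j .
\]
By orthogonality each inner sum has norm at most $\|\cL\|\le Ce^{c_1k(t_{\max}+1)}$. We fix $c_1$ so small that $\|M_0\|\le\frac14$ for all large $k$.

In the range of Lemma~\ref{l:nonstat} we have $|\xi-A_e^T\eta|\ge c(K+|\xi|+|\eta|)$, and hence
\[
W(\xi)/W(\eta)\le C^k(1+|\eta|/K)^{-k/2}\big(|\xi-A_e^T\eta|/K\big)^k .
\]
Outside that range, \eqref{e:escape} shows that $e$ contributes to $M_1$ only when $|\eta|<K$. In that case $|\xi|\le CK$, the ratio of weights is at most $C^k$, and Parseval's identity applies directly. Thus the columns of $M_1$ at frequency $\eta$ have $\ell^2$ norm at most $C^k(1+|\eta|/K)^{-k/2}$. For $k\ge2d+2$ these norms are summable. So $M_1$ is of trace class, and
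\[
\Delta(u,z)=\det\big(I-u(I-uM_0)^{-1}M_1\big)
\]
is holomorphic in $|u|<2$, $z\in\Omega_{k,K}$. Hadamard's inequality, applied to finite sections, gives
\begin{equation}\label{e:Had}
\log|\Delta(1,z)|\le C\sum_{\eta\in\ZZ^d}\log\bigg(1+\Big(\frac{C'}{1+|\eta|/K}\Big)^{k/2}\bigg)\le CkK^d .
\end{equation}
Indeed, the $\cO(K^d)$ terms with $|\eta|\le C'K$ are $\cO(k)$, and the others are at most $(C'K/|\eta|)^{d+1}$.

It remains to identify $\Delta$. For small $u$ we have $\log\Delta=-\sum_lu^l\tr(M^l-M_0^l)/l$; see \cite[\S IV.3]{GK}. The diagonal entries of $M_0^l$ vanish. By induction on $l$, $M^l(\xi,\eta)=W(\xi)\cL^l(\xi,\eta)W(\eta)^{-1}$. Therefore
\[
\tr(M^l-M_0^l)=\sum_\xi\tr\cL^l(\xi,\xi),
\]
and the sum converges absolutely. Insert $e^{-\epsilon|\xi|^2}$, apply Poisson summation, and let $\epsilon\to0$. On the relevant supports $F(x)-x\in(-2,2)^d$, and all fixed points of $F$ are nondegenerate, so the limit is $\tr^\flat\cL^l$. By Lemma~\ref{l:count}, $\Delta(1,z)=D(z,a)$ on $\Omega_{k,K}\cap\{\Re z>C\}$, which is nonempty for large $k$. The convex sets $\Omega_{k,K}$ exhaust $\CC$, so $D$ is entire. The estimate is \eqref{e:Had} with $K=|z|+k\rho$. \qed

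\section{Lower bounds}\label{s:lower}

We apply Baire's theorem to sets of the form
\begin{equation}\label{e:closed}
\{f:\ Z(z,zf)=b\text{ has at most }M\text{ solutions in }|z|<r\},
\end{equation}
where $b=0$ or $|b|=2$. They are closed in $\{\sup|f|<\frac12\}\subset C^\infty(X;\RR)$. Indeed, $Z-b$ is a quotient of entire functions depending continuously on $f$. By Hurwitz's theorem, a zero of order $p$ leaves at least $p$ zeros nearby after a small perturbation.

\subsection{From time changes to weights}
Let $E\subset C^\infty(X;\RR)$ be a vector space with a norm $\|f\|\ge\sup|f|$. On $E+iE$ put $\|h\|=\max(\|\Re h\|,\|\Im h\|)$. Fix $f_0\in E$ with $\sup|f_0|<\frac12$, and write
\[
T'_\gamma=T_\gamma+\int_\gamma f_0,\qquad z_1=\big(i+\tfrac1{100}\big)R,\qquad B_R=\{|z-z_1|<R/6\}.
\]

\begin{prop}\label{p:transfer}
For each $\epsilon>0$ there is $R_0$ such that the following holds for $R\ge R_0$, and for $b=0$ or $|b|=2$. Assume that:

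{\rm(a)} For all $f\in E$ with $\|f-f_0\|\le\epsilon$, the equation $Z(z,zf)=b$ has at most $M$ solutions in $|z|<3R$.

{\rm(b)} There are polynomials $g_\gamma(w)$, a number $w_0\in(0,1)$, and functions $h_w\in E+iE$, holomorphic in $|w|<w_0$ with values in $C^\infty(X)$, such that
\[
\begin{gathered}
\|h_w\|\le1,\quad g_\gamma(w)=e^{-\int_\gamma h_w}\qquad\text{for }|w|<w_0,\\
|g_\gamma(w)|\le e^{RT_\gamma/1000}\qquad\text{for }|w|\le(4/w_0)^{20}.
\end{gathered}
\]
Then $Z_*(z):=\exp\big(-\sum_\gamma c_\gamma g_\gamma(1)e^{-zT'_\gamma}\big)$ continues meromorphically from $\Re z\ge R/200$ to $B_R$. It takes the value $b$ at most $CM$ times there, where $C$ is an absolute constant.
\end{prop}

\begin{proof}
We use the variable $v$ defined by $z=z_1/(1-v)$, and put $r_0=1/400$. Then $|z|<3R$ for $|v|<\frac35$, and $\Re z\ge R/200$ for $|v|\le r_0$. Also $B_R\subset\{|v|<\frac15\}$. Take $R$ so large that $R/400-R/1000>\sigma_0$. Since $T'_\gamma\ge T_\gamma/2$, \eqref{e:sigma} shows that
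\begin{equation}\label{e:free}
\Re z\ge R/200,\quad|a_\gamma|\le e^{RT_\gamma/1000}\quad\Longrightarrow\quad\sum_\gamma\big|c_\gamma a_\gamma e^{-zT'_\gamma}\big|\le\tfrac1{10}.
\end{equation}
The exponential of such a sum is never equal to $b$. We apply Lemma~\ref{l:convex} three times.

\noindent\textbf{Step 1}: \emph{complex time changes.} We claim that for some $\epsilon_1\in(0,10^{-4})$, depending only on $\epsilon$,
\begin{equation}\label{e:step1}
h\in E+iE,\quad\|h\|\le\epsilon_1\quad\Longrightarrow\quad I\big(Z(z,z(f_0+h))-b,\tfrac13\big)\le CM .
\end{equation}
Put
\[
h^{(w)}=\tfrac25(w+w^{-1})\Re h+\tfrac{2i}3(w-w^{-1})\Im h,\qquad F(w,v)=Z\big(z,z(f_0+h^{(w)})\big)-b .
\]
Then $h^{(w)}$ is real for $|w|=1$, and $h^{(2)}=h$. Define $\vartheta\in(0,1)$ by $(\frac12)^{1-\vartheta}r_0^\vartheta=\frac13$, put $p_*=3^{1/\vartheta}$, and work in $\{\frac12<|w|<2p_*,\ |v|<\frac35\}$. For small $\epsilon_1$ we have $\sup|h^{(w)}|\le1/3000$ there, and $\|h^{(w)}\|\le\epsilon$ for $|w|=1$.

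By \eqref{e:free}, $F$ is holomorphic and nonzero for $|v|\le r_0$, so $\overline N(p_*,r_0)=0$. By (a), $\overline N(1,\frac12)\le M\log200$. Convexity gives $\overline N(3,\frac13)\le CM$, and then $\overline N(p,\frac13)\le CM$ for all $1\le p\le3$. Since $N\ge0$, the sub-mean value inequality on $|w-2|<1$ yields $N(2,\frac13)\le CM$. This proves \eqref{e:step1}.

\noindent\textbf{Step 2}: \emph{bounded potentials.} Let $h\in E+iE$ with $\|h\|\le1$, and put
\[
F(w,v)=Z\big(z,z(f_0+(1-w)h/z_1)\big)-b,\qquad|w|<3,\quad|v|<\tfrac35 .
\]
For large $R$ we have $\|(1-w)h/z_1\|\le\epsilon_1$. So $F$ is holomorphic and nonzero for $|v|\le r_0$, and \eqref{e:step1} gives $\overline N(\frac23,\frac13)\le CM$. Since $z(1-v)=z_1$, part 4 of Lemma~\ref{l:convex} shows that
\begin{equation}\label{e:step2}
I\big(Z(z,zf_0+h)-b,\tfrac13\big)\le CM .
\end{equation}

\noindent\textbf{Step 3}: \emph{large weights.} Put $w_1=(4/w_0)^{20}$ and define
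\[
F(w,v)+b=\begin{cases}Z(z,zf_0+h_w),&|w|<w_0,\ |v|<\frac12,\\[2pt]
\exp\big(-\sum_\gamma c_\gamma g_\gamma(w)e^{-zT'_\gamma}\big),&|w|<w_1,\ |v|<r_0.\end{cases}
\]
The two formulas agree on the overlap, and by Levi's theorem $F$ extends to the logarithmically convex hull. By \eqref{e:step2} and \eqref{e:free},
\[
\overline N(w_0/2,\tfrac13)\le CM,\qquad\overline N(w_1/2,r_0/2)=0 .
\]
The solution of $(\frac13)^{1-\vartheta}(r_0/2)^\vartheta=\frac14$ satisfies $\vartheta>\frac1{20}$. Hence $p:=\frac12w_0^{1-\vartheta}w_1^\vartheta\ge2$. The point $(p,\frac14)$ lies in the hull, and convexity gives $\overline N(p,\frac14)\le CM$. By the Poisson inequality $N(1,\frac14)\le3\overline N(p,\frac14)$. Finally, $F(1,v)=Z_*(z)-b$, and each of its zeros in $B_R$ contributes at least $\log\frac54$ to $N(1,\frac14)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:lower}}
We first build a weight which cuts exponentially many closed orbits off from all the others.

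\begin{lemm}\label{l:holes}
Fix $s>1$. There is $C_1$, independent of $f_0$, such that for all large $T$ there are polynomials $g_\gamma$ and a holomorphic family $h_w\in C^\infty(X)$, $|w|<e^{-C_1T}$, with $g_\gamma(w)=\exp(-\int_\gamma h_w)$ and
\begin{gather}
\label{e:h1}|g_\gamma(w)|\le\big(1+|w|e^{C_1T}\big)^{C_1T_\gamma/T},\qquad w\in\CC,\\
\label{e:h2}|h_w|_k\le|w|e^{C_1T}k!\,\Big(C_1\big(e^{C_1T}k^{s-1}+\rho_k(V)\big)\Big)^{k-1},\qquad k\ge1,
\end{gather}
and $\sup|h_w|\le|w|e^{C_1T}$. For $R\ge C_1$ the corresponding function $Z_*$ has at least $Re^{h_0T/2}$ zeros in $B_R$.
\end{lemm}

\begin{proof}
Through each $x\in X$ passes a disc $S_x$ of fixed radius in a coordinate hyperplane, uniformly transversal to $V$. Fix $t_1>0$ such that all the flow boxes $\varphi_{[-2t_1,2t_1]}(S_x)$ are embedded. By the bounds on the number of closed orbits and the pigeonhole principle, there are $m\ge e^{h_0T/2}$ distinct primitive orbits $\gamma_j$ whose periods $T_j$ lie in one subinterval of $[cT,T]$ of length $\delta_0$. Choose $x_j\in\gamma_j$. Let $Y_j\subset S_{x_j}$ be the disc of radius $r_1=e^{-CT}$ about $x_j$, with $C$ large.

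Suppose that $y\in Y_j$, $\varphi_t(y)\in Y_i$ and $|t|\le T_j/2$. Then $\operatorname{dist}(\varphi_t(x_j),x_i)\le\delta_0e^{-LT}$. By \eqref{e:sep}, $i=j$ and $|t|\le t_1$, which forces $t=0$. Consequently:
\begin{itemize}
\item the boxes $\varphi_{[0,t_1]}(Y_j)$ are disjoint;
\item a closed orbit $\gamma$ crosses $\bigcup_iY_i$ at most $CT_\gamma/T$ times;
\item $\gamma_j$ crosses $\bigcup_iY_i$ only at $x_j$.
\end{itemize}

The return map $\Phi_j$ to $S_{x_j}$ along $\gamma_j$ is defined on a disc of radius $e^{-CT}$ and has $C^2$ norm at most $e^{CT}$. Let $Y_j'$ be the disc of radius $r_2=e^{-C'T}$ about $x_j$, with $C'$ so large that $Y_j'\cup\Phi_j(Y_j')\subset\frac12Y_j$. Use coordinates centred at $x_j$ and the norm $\max(|y_u|,|y_s|)$. For large $T$ and $C'$, the linear part of $\Phi_j$ expands $y_u$ and contracts $y_s$ by at least $2$, and the nonlinear part has norm at most $|y|/4$ on $Y_j'$. Considering a point of largest norm, we see that $\{x_j\}$ is the only periodic orbit of $\Phi_j$ contained in $Y_j'$.

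Let $\phi$ be an $s$-Gevrey function with values in $[0,1]$, supported in $|y|<1$ and equal to $1$ on $|y|\le\frac12$. Put $\sigma=2\sigma_0+1$, and on $Y_j$ define
\[
g(y)=1-\phi(y/r_1)+J_{\gamma_j}e^{\sigma T'_{\gamma_j}}\phi(y/r_2).
\]
Then $0\le g\le e^{CT}$. Let $g_\gamma(w)$ be the product of $1+w(g(y)-1)$ over the crossings $y$ of $\gamma$ with $\bigcup_jY_j$. This gives \eqref{e:h1}. Take an $s$-Gevrey function $\psi$ supported in $(0,t_1)$ with integral $1$, and put
\[
h_w(\varphi_t(y))=-\psi(t)\log\big(1+w(g(y)-1)\big),\qquad y\in Y_j,\quad0<t<t_1,
\]
with $h_w=0$ elsewhere. The functions $\phi,\psi$ are $(k,k^{s-1})$-regular, and the flow box coordinates are $(k,\rho_k(V))$-regular. So for $|w|<e^{-C_1T}$ the function $h_w$ has models on balls of radius $c/(r_2^{-1}k^{s-1}+\rho_k(V))$, bounded together with their differentials by $|w|e^{CT}$. Cauchy's inequalities give \eqref{e:h2}.

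Suppose that $g_\gamma(1)\ne0$ and that $\gamma$ meets $Y_j'$ at $y$. Since $g=0$ on $\frac12Y_j\setminus Y_j'$, all iterates of $y$ under $\Phi_j$ stay in $Y_j'$, and so $y=x_j$. Thus $0\le g_\gamma(1)\le1$ unless $\gamma$ is an iterate of some $\gamma_j$. By \eqref{e:cg} and \eqref{e:sigma},
\[
Z_*(z)=e^{H(z)}\prod_{j=1}^m\big(1-e^{-(z-\sigma)T'_{\gamma_j}}\big),
\]
with $H$ holomorphic in $\Re z>\sigma-c$. For large $R$ the line $\Re z=\sigma$ meets $B_R$ in a segment of length at least $R/4$. For large $T$ each factor has at least $R$ zeros on it.
\end{proof}

\begin{proof}[Proof of part 1]
It suffices to show that for each integer $p$ the closed set
\[
\{f:\ N_f(r)\le\Psi(r)\text{ for all }r\ge p\}
\]
has empty interior. Otherwise it contains all smooth $f$ with $\|f-f_0\|_{C^k}\le\epsilon$, for some $f_0,k,\epsilon$. Give $E=C^\infty(X;\RR)$ the $C^k$ norm and use Lemma~\ref{l:holes} with $s=2$. By \eqref{e:h2}, $\|h_w\|\le1$ for $|w|<w_0=e^{-C_kT}$. By \eqref{e:h1}, $|g_\gamma(w)|\le e^{C_k'T_\gamma}$ for $|w|\le(4/w_0)^{20}$, with $C_k'$ independent of $T$. Hence Proposition~\ref{p:transfer} applies with $b=0$, one fixed large $R$, and all large $T$. It gives $Re^{h_0T/2}\le C\Psi(3R)$, which fails as $T\to\infty$.
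\end{proof}

\begin{proof}[Proof of part 2]
Let $E$ be the space with norm \eqref{e:Eom}. For $f\in E$ with $\sup|f|<\frac12$, Lemma~\ref{l:jets} shows that $V_f$ is $(k,\omega_k)$-regular, so $\rho_k(V_f)=\cO(\omega_k)$.

Use Lemma~\ref{l:holes} with $s=1+\alpha/2$, so that $k^{s-1}\le\omega_k^{1/2}$, and put $\delta=h_0/8C_1$. Suppose that $N_f(r)\le r\omega^\delta_{\lfloor cr\rfloor}$ for all $r\ge p$ and all $f$ in a ball about $f_0$. For large $R$ put $k_0=\lfloor3cR\rfloor$, and define $T$ by $e^{C_1T}=\omega_{k_0}^{1/2}$. If $A$ is large, depending only on $V$ and $\omega$, then
\[
C_1\big(e^{C_1T}k^{s-1}+\rho_k(V)\big)\le\begin{cases}A\omega_k,&k\ge k_0,\\ e^{C_1T}A\omega_k,&k<k_0.\end{cases}
\]
So $\|h_w\|\le2|w|e^{C_1k_0T}$, and we may take $w_0=e^{-2C_1k_0T}$. By \eqref{e:h1}, $|g_\gamma(w)|\le e^{Ck_0T_\gamma}$ for $|w|\le(4/w_0)^{20}$, where $C$ depends only on $C_1$. Thus (b) holds if $c$ is small in terms of $C_1$. Proposition~\ref{p:transfer} gives
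\[
R\,\omega_{k_0}^{2\delta}=Re^{h_0T/2}\le CR\,\omega_{k_0}^\delta,
\]
which fails as $R\to\infty$. Baire's theorem completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t:gevrey}}
Compactly supported weights are too costly for the sharp exponent, so we use trigonometric polynomials.

By Rouch\'e's theorem, $x^d-3x^{d-1}-1$ has $d-1$ roots inside the unit circle and one outside. Let $A\in{\rm SL}(d,\ZZ)$ be the square of its companion matrix, and let $\Lambda>1$ be the expanding eigenvalue of $A$. The characteristic polynomial of $A$ is irreducible over $\mathbb Q$: otherwise one factor would have all its roots inside the unit circle and a nonzero integer constant term. Let $V=\partial_t$ on the mapping torus $X$ of $A$ acting on $\TT^d=\RR^d/\ZZ^d$. This flow is Anosov with orientable bundles.

Consider the Banach algebra of functions on $\TT^d$ with norm
\[
\|f\|_s=\sum_{\xi\in\ZZ^d}|\hat f(\xi)|e^{|\xi|^{1/s}} .
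\]
Fix $\psi\in C_{\rm c}^\infty((0,1);[0,2])$ with integral $1$, which is $s$-Gevrey if $s>1$. We identify $f$ with the function $\psi(t)f(x)$ on $X$. Let $E$ consist of the real elements of the algebra, with norm $2\|f\|_s$. If $s>1$, then $V_f$ is $s$-Gevrey. If $s=1$, then $V_f$ has the same zeta functions as the suspension of $A$ with roof $1+f$, which is an analytic flow on an analytic manifold. In both cases Theorem~\ref{t:upper} bounds the order by $\varrho:=1+ds$. We show that the order equals $\varrho$ for a residual set of $f$ in the ball $\|f\|_s<\epsilon_0:=10^{-5}$.

Suppose that $Z(z,zf)$ has order less than $\varrho$. By Nevanlinna's first main theorem, centred at $2\sigma_0$, there is an integer $p$ such that $f$ lies in the set \eqref{e:closed} with $M=r^{\varrho-1/p}$, for all $r\ge p$ and all $|b|=2$. By Baire's theorem, it suffices to derive a contradiction from the assumption that this holds, with one $p$, for all $f$ in a ball about some $f_0$ with $\|f_0\|_s<\epsilon_0$.

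\noindent\textbf{Step 1}: \emph{the weight.} Fix a small $\eta>0$ and let $l_0$ be large. The set $\Gamma$ of fixed points of $A^{l_0}$ has $m=|\det(A^{l_0}-I)|\asymp\Lambda^{l_0}$ elements. By Minkowski's theorem, the lattice of row vectors $\ZZ^d(A^{l_0}-I)$ contains some $\xi\ne0$ with $|\xi|\le Cm^{1/d}$. Let $B$ be the integer matrix with rows $\xi,\xi A,\dots,\xi A^{d-1}$. Irreducibility gives $\det B\neq0$, and
\[
\|B\|\le Cm^{1/d},\qquad B\Gamma=\{0\}\subset\TT^d,\qquad BA=A'B,
\]
where $A'$ is the companion matrix of the characteristic polynomial of $A$. Put
\[
G(y)=\tfrac12+\tfrac12\prod_{i=1}^d\cos^2(\pi y_i),\qquad g(x)=G(Bx)^Q,\qquad P_l=\sum_{A^lx=x}\ \prod_{j=0}^{l-1}g(A^jx),
\]
with an integer $Q$ to be chosen. Then $0<g\le1$ and $g|_\Gamma=1$, so $P_{l_0}\ge m$.

Partition $\TT^d$ into finitely many sets of diameter less than an expansivity constant of $A'$, one of them a neighbourhood of $0$. On the others $G\le\kappa<1$. A periodic point of $A'$ is determined by its itinerary, so $P_l\le|\det B|\,(1+C\kappa^Q)^l$. We fix $Q$, independent of $l_0$, such that $P_l\le|\det B|\,e^{\eta l}$.

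The Fourier coefficients of $g$ are nonnegative, have sum $1$, and are supported in a ball of radius $CQm^{1/d}$. Therefore
\begin{equation}\label{e:R}
\|g\|_s\le e^{\epsilon_0R}\qquad\text{for }R:=C_\eta m^{1/(ds)}.
\end{equation}
From now on $M=(3R)^{\varrho-1/p}$ and $h=-\log g$.

\noindent\textbf{Step 2}: \emph{removing $f_0$.} For $\tau\in\CC$ with $|\tau|\le2R$, put $\tilde g=ge^{\tau f_0}$, so that $\|\tilde g\|_s\le e^{3\epsilon_0R}$. For $\gamma$ corresponding to a fixed point $x$ of $A^l$ we have $T_\gamma=l$, and we put
\[
g_\gamma(w)=\prod_{j=0}^{l-1}\big(1+w(\tilde g(A^jx)-1)\big),\qquad h_w=-\log\big(1+w(\tilde g-1)\big),\qquad w_0=e^{-4\epsilon_0R}.
\]
For large $R$ condition (b) holds, because $|g_\gamma(w)|\le e^{100\epsilon_0Rl}$ for $|w|\le(4/w_0)^{20}$. By Proposition~\ref{p:transfer}, $Z(z,(z-\tau)f_0+h)$ takes each value $b$ with $|b|=2$ at most $CM$ times in $B_R$.

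Now substitute $z=z_1+Rv/6$ and $\tau=z_1+Rw/6$, where $|v|<1$ and $|w|<3$. The meromorphic function $F(w,v)=Z(z,(z-\tau)f_0+h)-b$ is holomorphic and nonzero for $|v|\le\frac1{100}$, by \eqref{e:free}. So $\overline N(1,\frac12)\le CM$. By part 4 of Lemma~\ref{l:convex}, $Z(z,h)$ takes the value $b$ at most $CM$ times in $|z-z_1|<R/24$.

\noindent\textbf{Step 3}: \emph{counting.} Put $u=e^{-z}$ in the case of $\zeta_{\rm R}$, and $u=e^{-z}/\Lambda$ in the case of $\zeta_1$. Since $|\det(I-A^{-l})|\asymp\Lambda^l$, in both cases
\[
Z(z,h)=Y(u):=\exp\Big(-\sum_{l\ge1}p_lu^l/l\Big),\qquad p_l\asymp P_l .
\]
The function $Y$ is meromorphic in $\CC$ and has no zeros or poles in $|u|<e^{-\eta}$. By \eqref{e:sigma} it omits the values $|b|=2$ in a fixed disc $|u|<c$. By periodicity, each solution of $Y(u)=b$ in $|u|<8$ gives at least $cR$ solutions in $|z-z_1|<R/24$. So there are at most $CM/R$ of them. Cartan's identity \cite[Chapter 1]{Ha} expresses the Nevanlinna characteristic of $Y/2$ as the mean of the counting functions of these values. Hence the characteristic of $Y$ at radius $8$ is at most $M':=C(1+M/R)$.

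It follows that $Y$ has $\cO(M')$ zeros and poles $u_j$ in $|u|<4$, and that the mean of $\big|\log|Y|\big|$ on $|u|=4$ is $\cO(M')$. Differentiating the Poisson--Jensen formula $l$ times at $0$ gives
\[
p_l=\sum_j\pm\big(u_j^{-l}-(\bar u_j/16)^l\big)+\cO(l4^{-l}M')=\cO(M'e^{\eta l}).
\]
Taking $l=l_0$ yields $M'\ge cm^{1-\eta/\log\Lambda}$. By \eqref{e:R}, for large $l_0$,
\[
(3R)^{\varrho-1/p}=M\ge c_\eta R^{1+ds(1-\eta/\log\Lambda)} .
\]
This fails as $l_0\to\infty$ if $\eta$ is small. So for a residual set of $f$ both zeta functions have order $\varrho$.

Finally, suppose that for such an $f$ the zeros of $\zeta_1$ have exponent of convergence less than $\varrho$. By Hadamard's theorem $\zeta_1=e^{P}\Pi$, where $P$ is a polynomial of degree $\varrho\ge3$ and $\Pi$ has smaller order. On some ray in $\Im\lambda>0$ we have $\Re P\le-c|\lambda|^\varrho$ for large $|\lambda|$. Then $\zeta_1\to0$ along this ray, whereas the defining series shows that $\zeta_1\to1$. \qed

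\section{The trace formula}\label{s:trace}

Put $D(z)=\zeta_1(iz)$ and $\Phi(z)=\int\phi(t)e^{zt}dt$. The left hand side of \eqref{e:trace} is the sum of $\Phi$ over the zeros of $D$, all of which lie in $\Re z<\sigma_0$.

\begin{proof}[Proof of Theorem~\ref{t:trace}, part 1]
The assumption gives $\log\rho_k(V)=o(k)$. By \eqref{e:main}, for every $\epsilon>0$,
\[
\log|D(z)|\le C_\epsilon e^{\epsilon r}\langle z\rangle^d,\qquad\Re z\ge-r,\quad r\ge1 .
\]
Also $\log|D|\ge-\frac1{10}$ on $\Re z=\sigma_0$. Apply Jensen's formula and the sub-mean value inequality on discs of radius $Cr$ centred at $\sigma_0+iy$. In the box $\{-r-1\le\Re z\le\sigma_0,\ |\Im z-y|\le1\}$, the number of zeros and the integral of $\big|\log|D|\big|$ are then both $\cO_\epsilon(e^{\epsilon r}\langle y\rangle^d)$, for every $\epsilon>0$. If $\supp\phi\subset[t_0,\infty)$ with $t_0>0$, then
\[
|\Phi(z)|+|\Phi'(z)|\le C_Ne^{t_0\Re z}\langle z\rangle^{-N},\qquad\Re z\le\sigma_0 .
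\]
Taking $\epsilon<t_0$ proves absolute convergence.

Let $\chi_r(z)=\chi(\Re z+r)$, where $\chi$ is smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Since $D'/D=2\partial\log|D|$, Stokes' formula and an integration by parts give
\[
\frac1{2\pi i}\int_{\Re z=\sigma_0}\frac{D'}{D}\,\Phi\,dz=\sum_{D(z)=0}\chi_r(z)\Phi(z)-\frac2\pi\int_\CC\log|D|\ \partial(\Phi\,\bar\partial\chi_r)\,dxdy .
\]
To justify this, insert a cutoff in $\Im z$ and remove it using the bounds above. The last integral is $\cO(e^{(\epsilon-t_0)r})$, which tends to $0$ as $r\to\infty$. On the left, $D'/D=\sum c_\gamma T_\gamma e^{-zT_\gamma}$, and Fourier inversion gives the right hand side of \eqref{e:trace}.
\end{proof}

\begin{proof}[Proof of parts 2 and 3]
Suppose that $\sum|\hat\phi(\mu)|<\infty$ for all $\phi$ supported in $[t_1,t_2]$, where $0<t_1<t_2$. By the Banach--Steinhaus theorem the sum is at most $C\|\phi\|_{C^N}$ for some $N$. Take $\phi=\phi_0(t)e^{-z_0t}$, with $\phi_0$ fixed and $\int\phi_0=1$. Then $|\Phi|\ge\frac12$ on a disc of fixed radius about $z_0$, so this disc contains at most $C\langle z_0\rangle^Ne^{t_2|z_0|}$ zeros. Hence the number of resonances in $|\mu|<r$ is $\cO(e^{2t_2r})$.

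Part 3 now follows from part 1 of Theorem~\ref{t:lower} with $\Psi(r)=e^{r^2}$. For part 2, apply part 2 of Theorem~\ref{t:lower} to an analytic Anosov flow, with $\omega_k=e^{\epsilon k/2}$. We obtain a time change with $\|V_f\|_{C^k}\le Ce^{\epsilon k^2}$ and $N_f(r)\ge e^{cr}$ for an unbounded set of $r$. It remains to take $t_2<c/2$.
\end{proof}

\appendix
\section{Proofs of the preliminary lemmas}\label{s:app}

\begin{proof}[Proof of Lemma~\ref{l:section}]
By compactness there are transversal discs $S_1,\dots,S_p$ in coordinate hyperplanes, and compact sets $S_i'$ in their interiors, such that $\bigcup S_i'$ meets every orbit segment of length $1$. Suppose that $S_1,\dots,S_{i-1}$ have already been replaced by disjoint closed transversal discs. A short orbit segment through $x\in S_i'$ meets these in a finite set. So there are a small closed disc in $S_i$ centred at $x$, and an interval of small times $t$, such that the image of the disc under $\varphi_t$ misses them. Cover $S_i'$ by finitely many of the concentric discs of half the radius. Move the corresponding full discs by distinct admissible times. Their images are disjoint, being at different levels of a flow box over $S_i$. At the end let $\Sigma'$ be the union of the images of the closed half-size discs.
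\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:jets}]
Models can be composed after decreasing $c$. On half of its ball a model has second derivatives $\cO(\rho)$, so the holomorphic inverse function theorem inverts it on a ball of radius $c'/\rho$. In both cases the $k$-jet of the result depends only on the $k$-jets of the data. Changes of charts are analytic, hence regular. The Taylor polynomials of $V$ and $a$ are models, and their differentials are bounded by $C\sum_jj(C\rho|y|)^{j-1}\le C$ at distance $|y|\le c/\rho$ from the centre.

For the flow it suffices to treat a trajectory $x(\tau)$, $0\le\tau\le t$, in one chart. Let $P_\tau$ be the Taylor polynomial of order $k$ of $V$ at $x(\tau)$, and solve $\dot y=P_\tau(y)$ with complex initial data. By Gronwall's inequality, solutions starting within $c'/\rho$ of $x(0)$ stay within $c/\rho$ of $x(\tau)$, and the time $t$ map is holomorphic with bounded differential. Its derivatives of order at most $k$ at $x(0)$ satisfy the same variational equations as those of $\varphi_t$, so it is a model of $\varphi_t$. To include the time variable write $\varphi_{t+\tau}=\varphi_\tau\circ\varphi_t$, and use the flow of the fixed vector field $P_t$ for complex times $|\tau|<c/\rho$. The integral of $a$ is handled by adjoining the equation $\dot u=a(x)$.
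\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:convex}]
The domain $\Omega$ is pseudoconvex and $H^2(\Omega;\ZZ)=0$, so the second Cousin problem is solvable \cite[\S5.5]{H2}. Thus $F=F_1/F_2$, where $F_1,F_2$ are holomorphic and coprime at every point. Their common zeros are isolated, and neither vanishes on $v=0$. Put
\[
N(w,r)=\frac1{2\pi}\int_0^{2\pi}\log|F_1(w,re^{it})|\,dt-\log|F_1(w,0)| .
\]
By Jensen's formula $N(w,r)=I(F_1(w,\cdot),r)$. This gives part 1, nonnegativity, and monotonicity in $r$. The function $\log|F_1|$ is plurisubharmonic and $\log|F_1(w,0)|$ is harmonic, which gives part 2. The mean of a plurisubharmonic function over the torus $\{|w|=p,\ |v|=r\}$ is convex in $(\log p,\log r)$. The mean of $\log|F_1(w,0)|$ over $|w|=p$ is affine in $\log p$. This gives part 3.

In part 4 the latter mean equals $\log|F_1(0,0)|$. Define $\tilde N$ by the same formula, with $F_1(wv,v)$ in place of $F_1(w,v)$. It is nonnegative and subharmonic in $w$, and its mean over $|w|=2$ is $\overline N(2r,r)$. By the Poisson inequality,
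\[
I(v\mapsto F(v,v),r)\le\tilde N(1,r)\le3\overline N(2r,r).\qedhere
\]
\end{proof}

\end{document}
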